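\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\a{{\mathfrak{a}}} \def\m{{\mathfrak{m}}} \def\n{{\mathfrak{n}}}
\def\p{{\mathfrak{p}}} \def\cc{{\mathfrak{c}}} \def\M{{\mathcal{M}}}
\def\Z{{\mathbb{Z}}} \def\Q{{\mathbb{Q}}} \def\R{{\mathbb{R}}}
\def\fpt{{\mathrm{c}}} \def\mult{{\mathrm{e}}}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{div} \DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\fit}{fit}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{cl}{Claim}

\title{On large F-pure thresholds}
\author{Claude}
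\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 13H15, 14B05}
\begin{document}

\begin{abstract}
We classify all $d$-dimensional F-pure local rings $(R,\m)$ whose F-pure
threshold $\fpt(\m)$ exceeds $d-3/2$, without assuming that they are normal,
Cohen-Macaulay or $\Q$-Gorenstein. For normal rings we find the largest value
of $\fpt(\m)$ for each Gorenstein index, for each multiplicity, and among
non-$\Q$-Gorenstein rings. We also prove the Gorenstein criterion conjectured
by Singh, Takagi and Varbaro, and the multiplicity bound conjectured by Huneke,
Musta{\c{t}}{\u{a}}, Takagi and Watanabe.
\end{abstract}

\maketitle

\section*{Introduction}
The F-pure threshold $\fpt(\m)$ of a $d$-dimensional F-pure local ring $(R,\m)$
lies between $0$ and $d$, and large values force mild singularities. Takagi and
Watanabe \cite[Theorem 2.7]{TW} proved that $\fpt(\m)>d-1$ only for regular
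rings. For a normal Cohen-Macaulay $\Q$-Gorenstein ring of index $r$, they
showed that $\fpt(\m)\le d-1-1/r$ if $r\ge2$, and that $\fpt(\m)=d-1$
characterizes the $\mathrm{cA}_n$-singularities. They made a conjecture about
the non-$\Q$-Gorenstein rings with $\fpt(\m)=d-1$.

Three later results are close to ours. Singh, Takagi and Varbaro \cite{STV}
extended the gap $1/r$ to a comparison of $\fpt(\m)$ with the F-injective
threshold, for pairs with $K_X+\Delta$ of index $r$. De Stefani,
N\'u\~nez-Betancourt and Smirnov \cite{DNS} proved that a normal ring with
$\fpt(\m)>d-2$ is strongly F-regular. In characteristic zero, Han \cite{Ha}
bounded the log canonical threshold of $\m$ by
$d-2\overline{e}_1(\m)/e_0(\m)$, where $\overline{e}_1$ is the first normal
Hilbert coefficient.

In this paper we remove the hypotheses from the theorem of Takagi and Watanabe
and replace its bound by the optimal one.

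In section $2$, we classify the F-pure local rings with $\fpt(\m)>d-3/2$
(Theorem \ref{main}). For $d\ge2$ the values which occur in this range are exactly
$$d,\qquad d-1,\qquad d-\frac32+\frac1{2r}\quad(r=3,5,7,\dots),$$
and each value of the last kind belongs to a single singularity, the product of
the cyclic quotient $\frac1r(1,-2)$ with a smooth germ. In particular, the
rings considered in \cite[Conjecture 2.9]{TW} do not exist. The proof starts
from a weighted characteristic $p$ counterpart of Han's inequality
(Proposition \ref{key}), which also gives the sharp bound
$\fpt(\m)\le d-2+2/\mult(R)$ for normal rings. The main difficulty is to exclude
certain determinantal rings which this inequality does not detect
(Lemma \ref{det}). Since $d-3/2$ is an accumulation point, it is a natural end
for the list, and we do not classify the rings at or below it.

In section $3$, we determine the maximum of $\fpt(\m)$ for every index $r\ge2$
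(Theorem \ref{index}). It is given by an elementary function of $r$, and it is
smaller than $d-1-1/r$ as soon as $r\ge4$. For non-$\Q$-Gorenstein rings of
dimension $d\ge3$ the maximum is $d-3/2$. We then prove that a normal F-pure
local ring is quasi-Gorenstein if and only if its F-pure and F-injective
thresholds agree (Theorem \ref{stv}). This was conjectured in \cite{STV} and
proved there when the anti-canonical cover is Noetherian. Pande \cite{Pa}
proved the corresponding statement for standard graded rings and left the local
case open.

In section $4$, we extend the multiplicity bound of \cite[Proposition 4.5]{TW},
with its case of equality, from regular rings to singular ones
(Theorem \ref{hmtw}). The inequality is Conjecture 5.1 of Huneke,
Musta{\c{t}}{\u{a}}, Takagi and Watanabe \cite{HMTW}. It was known in special
cases, notably for homogeneous systems of parameters in graded rings \cite{HTW}.

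\section{Preliminaries}
\subsection{F-pure threshold of the maximal ideal}
All rings are Noetherian of characteristic $p>0$, and they are F-finite except
in section $4$. The letter $q$ denotes a power of $p$. A \emph{Cartier map of
level $q$} on $R$ is an additive map $\phi\colon R\to R$ with
$\phi(a^qf)=a\phi(f)$. We write $\phi(h\,\cdot)$ for $f\mapsto\phi(hf)$. An
ideal $I$ is \emph{compatible} with $\phi$ if $\phi(I)\subset I$, and simply
\emph{compatible} if this holds for all $\phi$.

\begin{dfn}
Let $(R,\m)$ be an F-pure local ring. Let $n(q)$ be the largest $n$ such that
$\phi(\xi)=1$ for some $\xi\in\m^n$ and some Cartier map $\phi$ of level $q$.
The \emph{F-pure threshold} of $\m$ is $\fpt(\m)=\fpt(R,\m)=\lim_q n(q)/q$.
\end{dfn}

This agrees with the definition in \cite{TW}; see \cite[Section 2]{DNS}.

\begin{prop}[{\cite[Proposition 2.6]{TW}, \cite[Section 2]{DNS}}]\label{known}
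Let $(R,\m)$ be an F-pure local ring of dimension $d$.
\begin{enumerate}
\item $\fpt(\m)\le d$, with equality if $R$ is regular. If $\fpt(\m)>d-1$, then
$R$ is regular.
\item If $I\subset\m$ is compatible, then $R/I$ is F-pure and
$\fpt(R,\m)\le\fpt(R/I,\m/I)$.
\item If $R$ is normal and $\fpt(\m)>d-2$, then $R$ is strongly F-regular. If
moreover $R/\m$ is infinite, then $\m^2$ lies in every minimal reduction of $\m$.
\end{enumerate}
\end{prop}

In (3), $R$ is thus Cohen-Macaulay of minimal multiplicity. By \cite{Sa},
$\gr_\m R$ is then Cohen-Macaulay with Hilbert series
$(1+(\mult(R)-1)T)/(1-T)^d$.

\begin{rmk}\label{base}
Write $\widehat R=P/I$, where $(P,\n)$ is a power series ring over a coefficient
field. Let $k$ be the algebraic closure of this field, and let $\overline R$ be
the quotient by $I$ of the corresponding power series ring over $k$. By
Fedder's criterion \cite{Fe}, some Cartier map of level $q$ sends $\xi$ to $1$
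if and only if $\xi\notin I_q:=(\n^{[q]}:(I^{[q]}:I))/I$. The ideals $I_q$
commute with the extension to $\overline R$. Hence $\overline R$ is F-pure with
the same $\fpt(\m)$ as $R$. If $R$ is strongly F-regular, then the $I_q$ tend
to zero $\m$-adically by Chevalley's lemma, so $\overline R$ is strongly
F-regular too. In that case $R$ and $\overline R$ have the same Gorenstein
index, finite or infinite, by faithful flatness.
\end{rmk}

\subsection{Cartier maps and Noether normalization}
Let $R$ be a complete normal local domain, finite over
$A=k[[x_1,\dots,x_d]]\subset R$. Let $K\subset L$ be the fraction fields and
$\Nm\colon L\to K$ the norm. Fix a generator $\Phi$ of the Cartier maps of
level $q$ on $A$. If $k$ is perfect, we take
\begin{equation}\label{Phi}
\Phi(x^\alpha)=\textstyle\prod_i x_i^{(\alpha_i+1)/q-1}
\end{equation}
when all exponents are integers, and $\Phi(x^\alpha)=0$ otherwise. A nonzero
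$K$-linear map $w\colon L\to K$ is a rational section of
$\omega_R=\Hom_A(R,A)$, so it has a divisor $\Div(w)$ on $\Spec R$.

\begin{lem}\label{h}
For every Cartier map $\phi\ne0$ of level $q$ on $R$, there is a unique
$h\in L^\times$ with $w\circ\phi=\Phi\circ w(h\,\cdot)$.
\begin{enumerate}
\item $\Div(h)\ge(q-1)\Div(w)$. If a prime divisor $\Gamma$ is compatible with
$\phi$, then $\Div(h)\ge(q-1)(\Div(w)+\Gamma)$.
\item If $R$ has an $A$-basis $b_1,\dots,b_N$ and $D=\det(w(b_ib_j))$, then
$\Nm(h)/D^{q-1}\in A$. If there is a compatible $\Gamma$, this element is
divisible by the $(q-1)$-st power of a nonunit.
\end{enumerate}
\end{lem}
\begin{proof}
Existence and uniqueness follow from duality for field extensions. Let $\p$ be
a height one prime of $A$. Then $R_\p$ is a principal ideal domain, so
$\Hom_{A_\p}(R_\p,A_\p)$ has a generator $w_0$. Write $w=w_0(a\,\cdot)$. By
duality, the map $\phi_0$ defined by $w_0\circ\phi_0=\Phi\circ w_0$ generates
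the Cartier maps of level $q$ on $R_\p$. Thus $\phi=\phi_0(h_0\,\cdot)$ with
$h_0\in R_\p$, and $h_0$ vanishes to order at least $q-1$ along any compatible
divisor. Now
$$w(\phi(f))=w_0(\phi(a^qf))=\Phi(w(h_0a^{q-1}f)),$$
so $h=h_0a^{q-1}$. This proves (1). Since $\det(w_0(b_ib_j))$ is a unit of
$A_\p$, $D$ is a unit multiple of $\Nm(a)$. This proves (2).
\end{proof}

\section{Local rings with large F-pure threshold}
In this section $k$ is algebraically closed and $d\ge2$.

Let $R=k[[X_1,\dots,X_m]]/I$ be a normal domain of dimension $d$. Give the
variables positive integer weights. Let $F_j\subset R$ be the image of the
ideal of series of weight at least $j$, and put $G=\bigoplus F_j/F_{j+1}$.
Suppose that $G$ is Cohen-Macaulay and has a homogeneous system of parameters
of degrees $a_1=1,a_2,\dots,a_d$. Let $\beta_1,\dots,\beta_N$ be the degrees of
a basis of $G$ over the polynomial ring which these parameters generate, and put
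$$\gamma=\sum_i a_i-\frac2N\sum_i\beta_i .$$
This number depends only on the Hilbert series of $G$. Indeed, at $T=e^{-s}$
the series is a constant times $s^{-d}(1+\gamma s/2+\cdots)$.

For the $\m$-adic filtration, the first inequality below is the counterpart of
Han's \cite{Ha}, which is proved by Riemann-Roch on the normalized blow-up. We
use a discriminant instead.

\begin{prop}\label{key}
Let $\phi$ be a Cartier map of level $q$ on $R$ with $\phi(\xi)=1$ for some
$\xi\in\m^n$. Then $n\le\gamma(q-1)$. If $G$ is not reduced, or if a prime
divisor is compatible with $\phi$, then $n\le(\gamma-1/N)(q-1)$.
\end{prop}
\begin{proof}
Lift the parameters and the basis to $x_i,b_i\in R$. Let $v$ be the weighted
order on $A=k[[x_1,\dots,x_d]]$ with $v(x_i)=a_i$. Then
$F_j=\bigoplus_iA_{v\ge j-\beta_i}\,b_i$. The valuation ring $V\subset K$ of
$v$ has uniformizer $x_1$, and its integral closure $W$ in $L$ is finite over
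it by excellence. The lattice $\Lambda=\bigoplus_iVb_ix_1^{-\beta_i}$ is a ring
containing $x_1^{-j}F_j$ for all $j$. Hence $\Lambda\subset W$ and
$\m\subset x_1W$. Let $\lambda$ be the length of $W/\Lambda$ over $V$.

Choose a generator $w$ of the $W$-module $\Hom_V(W,V)$, and take $h$ and $D$ as
in Lemma \ref{h}. The form $(f,g)\mapsto w(fg)$ is unimodular on $W$, so
$v(D)=2\sum\beta_i+2\lambda$. Put $\epsilon=1$ if there is a compatible prime
divisor, and $\epsilon=0$ otherwise. By Lemma \ref{h} (2),
\begin{equation}\label{low}
v(\Nm h)\ge(q-1)\Bigl(2\sum\beta_i+2\lambda+\epsilon\Bigr).
\end{equation}

Put $\sigma=\sum a_i-1$. By \eqref{Phi},
$q\,v(\Phi(f))\ge v(f)-(q-1)\sum a_i$ for $f\in K$. Hence
$\Phi_V=\Phi(x_1^{\sigma(q-1)}\,\cdot)$ preserves $V$. The Cartier map $\psi$
on $L$ defined by $w\circ\psi=\Phi_V\circ w$ therefore preserves $W$, and
$\phi=\psi(hx_1^{-\sigma(q-1)}\,\cdot)$. Let $\nu_j$ be the normalized
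valuations at the maximal ideals of $W$, with residue degrees $f_j$. From
$\phi(\xi)=1$ we get $\nu_j(\xi hx_1^{-\sigma(q-1)})<q$, so
$$\nu_j(h)+(n-\sigma(q-1))\,\nu_j(x_1)\le q-1 .$$
Multiply by $f_j$ and sum. Since $\sum f_j\nu_j(h)=v(\Nm h)$ and
$\sum f_j\nu_j(x_1)=N$, \eqref{low} gives
$$\frac{nN}{q-1}\le N\gamma-\Bigl(N-\sum f_j\Bigr)-2\lambda-\epsilon .$$
We have $\sum f_j\le N$. If equality holds and $\lambda=0$, then
$\Lambda/x_1\Lambda=W/x_1W$ is reduced. This ring is the degree zero part of
the localization of $G$ at the nonzero homogeneous polynomials in the $x_i$.
As $\deg x_1=1$ and $G$ embeds in this localization, $G$ is then reduced.
\end{proof}

\begin{cor}\label{multbound}
Every $d$-dimensional F-pure normal local ring $(R,\m)$ satisfies
$$\fpt(\m)\le d-2+\frac2{\mult(R)} .$$
If $\gr_\m R$ is not reduced, then $\fpt(\m)\le d-2+1/\mult(R)$.
\end{cor}
\begin{proof}
We may assume that $\fpt(\m)>d-2$ and, by Remark \ref{base}, that
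$R=\overline R$. For the $\m$-adic filtration, Proposition \ref{known} (3)
gives $N=\mult(R)$ and $\gamma=d-2(N-1)/N$. Now apply Proposition \ref{key}.
\end{proof}

\begin{eg}\label{toric}
For a $\Q$-Gorenstein toric ring, \cite[Theorem 4.8]{HY} shows that $\fpt(\m)$
is the infimum, over toric valuations $v$ centered at $\m$, of the log
discrepancy of $v$ divided by $v(\m)$. Adjoining a variable adds $1$. For a
singular toric surface, $\m$ defines the reduced exceptional divisor on the
minimal resolution. So $\fpt(\m)$ is the least log discrepancy of an interior
lattice point of the cone.

(i) The $N$-th Veronese subring of $k[[U,V]]$ has multiplicity $N$ and
$\fpt(\m)=2/N$. Thus the first bound in Corollary \ref{multbound} is attained
for every dimension and multiplicity.

(ii) Let $r\ge2$, and let $a<b$ be integers prime to $r$. The cone spanned by
$(a,r)$ and $(b,r)$ gives a surface of index $r$, on which $(x,y)$ has log
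discrepancy $y/r$. Hence $\fpt(\m)=y/r$, where $y$ is the least denominator of
a rational number in the open interval $(a/r,b/r)$.

(iii) For $r=2l+1$ and $(a,b)=(1,2)$, the completion of this surface is
$$T_r=k[[U^iV^j\mid j\equiv2i \bmod r]]=k[[U^r,\,U^{l+1}V,\,UV^2,\,V^r]],$$
and $\fpt(\m)=(r+1)/2r$. The four generators $z_0,\dots,z_3$ annihilate the
$2\times2$ minors of
$\left(\begin{smallmatrix}z_0&z_1&z_2^l\\ z_1&z_2&z_3\end{smallmatrix}\right)$.
\end{eg}

The next lemma shows that a nontrivial deformation of this matrix lowers the
threshold to $d-3/2$ or below. We write $t=(t_1,\dots,t_{d-2})$ and $C=k[[t]]$.

\begin{lem}\label{det}
Let $R=k[[z_0,\dots,z_3,t]]/I_2(M)$ be an F-pure normal domain, where
$$M=\begin{pmatrix}z_0&z_1+s&g\\ z_1&z_2&z_3\end{pmatrix}.$$
Assume that $s\in(t)C$, and that $g\in C[z_2]$ is monic of degree $l\ge1$ and
has order $l$ as a power series. If $(s,g)\ne(0,z_2^l)$, then
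$\fpt(\m)\le d-3/2$.
\end{lem}
\begin{proof}
We may replace $R$ by the local ring of $C[z_0,\dots,z_3]/I_2(M)$ at the
origin. Put $z=z_2$ and $u=z_0/z_1$. Then
$$z_1=uz-s,\qquad z_0=u(uz-s),\qquad z_3=g/u,$$
and $z,u$ are algebraically independent over $C$ by a dimension count.

We first describe the Cartier maps on $R$. The entries of $M$ vanish
simultaneously only in codimension at least two. Elsewhere, $\Spec R$ is
locally isomorphic to one of
$$\Spec C[z,u,z_3]/(uz_3-g),\qquad \Spec C[z_0,w],$$
where $w=1/u$ and $z=ws+w^2z_0$. The form
$\eta=dt_1\wedge\dots\wedge dt_{d-2}\wedge dz\wedge du/u$ generates the
canonical module on the first chart. On the second it equals
$\pm w\,dt_1\wedge\dots\wedge dt_{d-2}\wedge dz_0\wedge dw$. So $\Div(\eta)$ is
the prime divisor $E=\{w=0\}=V(z_1,z_2,z_3)$. The iterated Cartier operator
sends $f\eta$ to $\Psi(f)\eta$, where $\Psi$ acts on monomials in $t,z$ by
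\eqref{Phi} and on powers of $u$ by $u^i\mapsto u^{i/q}$ (zero if $q\nmid i$).
Therefore the nonzero Cartier maps of level $q$ on $R$ are the maps
$\Psi(h\,\cdot)$ with $\Div(h)\ge(q-1)E$.

Suppose that $\Psi(h\xi)=1$ with $\xi\in\m^n$. After moving a unit from $h$ to
$\xi$, we may assume that $h$ is a polynomial in $z_0,\dots,z_3$ over $C$. Write
$h=h(z,u)=\sum_jh_j(u)z^j$ with $h_j\in C[u^{\pm1}]$. Let $v$ be the monomial
valuation with $v(t_i)=v(z)=1$ and $v(u)=0$.

\begin{cl}
$v(h)\ge(q-1)/2$.
\end{cl}
\begin{proof}[Proof of Claim]
Extend $v|_C$ to an algebraic closure $\Omega$ of the fraction field of $C$.
All roots of $g$ have value at least $1$, and by hypothesis there is a root
$\rho$ with $(s,\rho)\ne(0,0)$. The formulas for the $z_i$ and the vanishing of
$h$ along $E$ give, for a new variable $y$,
\begin{equation}\label{two}
h(\rho+uy,\,u)\in\Omega[u,y],\qquad
h(ws+w^2y,\,1/w)\in w^{q-1}\Omega[w,y].
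\end{equation}
Let $\pi$ be one of $s,\rho$ having the smaller value, and put
$\kappa=v(\pi)\ge1$. Divide $h(\pi Z,u)$ by a coefficient of least value and
reduce to the residue field $k'$ of $\Omega$. We obtain a nonzero
$H\in k'[Z,u^{\pm1}]$. Its degree $j_0$ in $Z$ is the largest index which
minimizes $v(h_j)+j\kappa$. Replacing $y$ by $\pi y$ in \eqref{two} and
reducing, we see that $H$ satisfies \eqref{two} over $k'$, with $s,\rho$
replaced by the residues $\bar s,\bar\rho$ of $s/\pi,\rho/\pi$. These are not
both zero.

Take indeterminates $b,c$ and substitute
$$Z=\frac{\bar su+\bar\rho c}{u^2+bu+c}.$$
This element is transcendental over $k'(u)$, so $H$ becomes a nonzero rational
function of $u$ over $k'(b,c)$. We have $Z=\bar\rho+O(u)$ at $u=0$ and
$Z=\bar sw+O(w^2)$ at $u=\infty$. By \eqref{two}, the function is regular at
$0$ and has a zero of order at least $q-1$ at $\infty$. Its only possible poles
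are the two roots of $u^2+bu+c$, and they have order at most $j_0$. Hence
$q-1\le2j_0$.

For $j<j_0$ we have $v(h_j)\ge(j_0-j)\kappa\ge j_0-j$, and $v(h_j)\ge0$ for all
$j$. Thus $v(h)=\min_j(v(h_j)+j)\ge j_0$.
\end{proof}
We have $v(\m)\ge1$, and $q\,v(\Psi(f))\ge v(f)-(d-1)(q-1)$ for all $f$. Taking
$f=h\xi$ and using the claim, we get $n\le(d-3/2)(q-1)$.
\end{proof}

We can now prove the classification. The ring $\overline R$ is that of Remark
\ref{base}; it is just $\widehat R$ if the residue field is algebraically closed.

\begin{thm}\label{main}
Let $(R,\m)$ be an F-finite F-pure local ring of dimension $d\ge2$. Then
$\fpt(\m)>d-3/2$ if and only if $\overline R$ is isomorphic to one of the
following rings.
\begin{enumerate}
\item $k[[t_1,\dots,t_d]]$. Here $\fpt(\m)=d$.
\item $k[[x,y,t_1,\dots,t_{d-1}]]/(xy-f)$ with
$0\ne f\in(t)^2k[[t_1,\dots,t_{d-1}]]$. Here $\fpt(\m)=d-1$.
\item $k[[y_1,\dots,y_m,t_1,\dots,t_{d-1}]]/(y_iy_j\mid i<j)$ with $m\ge2$.
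Here $\fpt(\m)=d-1$.
\item $T_r[[t_1,\dots,t_{d-2}]]$ with $r\ge3$ odd. Here
$\fpt(\m)=d-\frac32+\frac1{2r}$.
\end{enumerate}
\end{thm}
\begin{proof}
In (2) and (3), Fedder's criterion shows that $(t_1\cdots t_{d-1})^{q-1}$ is
sent to $1$ by a Cartier map. So the stated values follow from Proposition
\ref{known} (1) and Example \ref{toric}. For the converse, assume that
$R=\overline R$ and $\fpt(\m)>d-3/2$.

\emph{Step 1. The tangent cone.} In Steps 1--3 we assume that $R$ is normal.
By Corollary \ref{multbound}, $\mult(R)\le3$ and $G_0=\gr_\m R$ is reduced. If
$\mult(R)=1$, we are in case (1). If $\mult(R)=2$, then $R$ is a hypersurface
whose quadratic part is not a square. In any characteristic such a form has a
hyperbolic plane $xy$ as a summand, and the formal splitting lemma gives case (2).

Let $\mult(R)=3$. Then $R=P/I$, where $(P,\n)$ is a power series ring in $d+2$
variables, and $G_0$ is defined by three independent quadrics. By the
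Hilbert-Burch theorem, $I=I_2(M)$ for a $2\times3$ matrix $M$, and these
quadrics are the minors of the linear part $M_0$ of $M$. The
Kronecker-Weierstrass normal form (see \cite{CJ}) writes $M_0$ as a
concatenation of scroll, Jordan and nilpotent blocks in disjoint sets of
variables. A Jordan or nilpotent block with at least two columns has the square
of a variable as a minor, up to sign. A zero column, or two one-column Jordan
blocks with the same eigenvalue, gives a zero minor. Neither can happen. So
$M_0$ consists of scroll blocks and one-column Jordan blocks with distinct
eigenvalues. According as there are three, two or at most one of the latter, we
may take $M_0$ to be
$$\begin{pmatrix}z_1&0&z_3\\0&z_2&z_3\end{pmatrix},\qquad
\begin{pmatrix}z_0&z_1&0\\0&z_2&z_3\end{pmatrix},\qquad
\begin{pmatrix}z_0&z_1+s&g\\z_1&z_2&z_3\end{pmatrix}.$$
The remaining variables are called $t_i$. In the third matrix
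$s\in\{0,t_1\}$ and $g\in\{0,z_2,t_j\}$.

\emph{Step 2. The first two matrices do not occur.} Give weight $2$ to
$z_1,z_2,z_3$ in the first case and to $z_0,z_3$ in the second. Give weight $1$
to all other variables. The columns of $M$ then have weight at least $(2,2,2)$,
respectively $(2,1,2)$. Let $M_1$ be the part of $M$ of exactly these weights.
Its linear part is $M_0$, so $I_2(M_1)$ has height two. The relations among the
minors of $M_0$, or of $M_1$, are generated by the rows, and these relations
lift. It follows that the weighted graded ring $G$ of $R$ is the Cohen-Macaulay
ring defined by $I_2(M_1)$, and that the tangent cone of $G$ is $G_0$. The
element $t_1$, respectively $z_1+z_2$, has weight one and is a nonzero divisor
on $G_0$, hence on $G$. The Hilbert-Burch resolution gives the Hilbert series
$$\frac{1+2T^2}{(1-T)^{d-1}(1-T^2)},\quad\text{respectively}\quad
\frac{1+T+2T^2}{(1-T)^{d-1}(1-T^2)}.$$
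Thus $\gamma=d-5/3$, respectively $\gamma=d-3/2$. This contradicts Proposition
\ref{key}.

\emph{Step 3. The third matrix.} Take the entries of $M$ in positions
$(1,1)$, $(2,1)$, $(2,2)$, $(2,3)$ as the coordinates $z_0,\dots,z_3$. Then $M$
itself has the third shape, with $s\in(t)+\n^2$ and $g\in(z_2,t)+\n^2$.

We first arrange that $s,g\in k[[z_2,t]]$. Give the $z_i$ weight $1$ and the
$t_i$ weight $2$, so that $s$ has weight at least $2$. Let $\nu\ge2$ be the
least weight of a term of $s$ or $g$ divisible by $z_0$, $z_1$ or $z_3$. Let
$\alpha$ be homogeneous of weight $\nu-1$, and let $g_1\in k$ be the
coefficient of $z_2$ in $g$. After each operation below we again take the same
four entries as coordinates. Modulo terms of weight greater than $\nu$, the
changes are as follows.
$$
\begin{array}{l|cc}
\text{operation}&\text{added to }s&\text{added to }g\\ \hline
\mathrm{row}_1+\alpha\,\mathrm{row}_2&\alpha z_2&\alpha z_3\\
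\mathrm{col}_2+\alpha\,\mathrm{col}_1&\alpha z_0&-g_1\alpha z_1\\
(1+\alpha)\,\mathrm{col}_1&-\alpha z_1&0\\
\mathrm{col}_1+\alpha\,\mathrm{col}_3&-\alpha z_3&0\\
\mathrm{col}_3+\alpha\,\mathrm{col}_1&0&\alpha z_0\\
\mathrm{col}_3+\alpha\,\mathrm{col}_2&0&\alpha z_1
\end{array}
$$
Used in this order, they remove all the unwanted terms of weight $\nu$. The
process converges as $\nu\to\infty$.

Since $R$ is a domain, $g\ne0$; let $l=\ord g$. After a substitution
$t_i\mapsto t_i+\lambda_iz_2$ with general $\lambda_i\in k$, the series $g$
contains $z_2^l$. By Weierstrass preparation and a rescaling of the third
column, $g$ becomes monic of degree $l$ in $z_2$. Write $s=s_0+z_2s_1$ with
$s_0\in k[[t]]$. Adding $s_1$ times the second column to the first replaces $s$
by $s_0$ and leaves $z_2,z_3,t,g$ unchanged. Lemma \ref{det} now forces $s=0$
and $g=z_2^l$. So $R$ maps onto $T_{2l+1}[[t]]$ by Example \ref{toric} (iii).
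Both are domains of dimension $d$, and we are in case (4).

\emph{Step 4. Non-normal rings.} Let $R'=\prod R_i$ be the normalization of
$R$, with $R_i$ local, and let $\cc\subset\m$ be the conductor. On a reduced
ring, every Cartier map extends to the normalization and preserves the
conductor (see \cite[1.2.E]{BK}). Call an ideal of $R'$ \emph{stable} if it is
preserved by the extensions of all Cartier maps on $R$. Stable ideals are
radical because $R$ is F-pure, and their minimal primes are stable. A proper
stable ideal contracts to a compatible ideal of $R$, so it has dimension at
least $d-1$ by Proposition \ref{known} (1) and (2).

Therefore $R'/\cc$ is reduced of pure dimension $d-1$. It is normal, since
otherwise its conductor would give a stable ideal of smaller dimension. So each
local ring $C_i=R_i/\cc R_i$ is a normal domain of dimension $d-1$, and
$\cc R_i$ is a height one prime. By Proposition \ref{known}, $B=R/\cc$ is
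regular of dimension $d-1$, and $B\subset C_i$ is a finite extension.

Choose $\phi$ and $\xi\in\m^n$ with $\phi(\xi)=1$ and $n>(d-3/2)(q-1)$. On $B$,
the map $\phi$ induces a nonzero map $\Phi(h\,\cdot)$ which extends to $C_i$.
By \cite[Proposition 5.2, Theorem 5.7]{ST}, this implies that $B\subset C_i$ is
generically separable, and that the pullback of $\Div(h)/(q-1)$ is at least the
ramification divisor. A ramified prime divisor with ramification index $m_0$
has coefficient at least $\max\{m_0-1,1\}\ge m_0/2$ in the ramification
divisor. If there were one, we would have $\ord h\ge(q-1)/2$. But
$\Phi(h\xi)=1$ gives $n+\ord h\le(d-1)(q-1)$, a contradiction. By purity of the
branch locus $C_i$ is \'etale over $B$, so $C_i=B$.

Hence $R$ is the fiber product of the $R_i$ over $B$. The Cartier maps of $R$
induce Cartier maps of $R_i$ which are compatible with the prime divisor
$\cc R_i$. In particular the threshold of $R_i$ exceeds $d-2$, so Proposition
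\ref{key} applies to its maximal-adic filtration. It gives
$d-3/2<d-2+1/\mult(R_i)$, so $R_i$ is regular. Thus $R_i\cong B[[y_i]]$
compatibly with the projections to $B$, and we are in case (3).
\end{proof}

\begin{rmk}
By Theorem \ref{main}, a normal ring with $\fpt(\m)=d-1$ is a hypersurface. So
\cite[Conjecture 2.9]{TW} holds vacuously. It was suggested by
\cite[Remark 2.8]{TW}, which assigns the value $d-1$ to the ring defined by the
maximal minors of a generic $2\times(d-1)$ matrix. The correct value is $2$;
see the computation for determinantal rings in \cite{STV}.
\end{rmk}

\section{F-pure threshold and the canonical module}
Let $r\ge2$. The fractions $a/r$ with $a\in\Z$ prime to $r$ cut the real line
into open intervals. In each interval take the least denominator of a rational
number, and let $y(r)$ be the largest of these least denominators. For example,
$$y(2)=1,\quad y(4)=y(6)=2,\quad y(8)=y(12)=3,\quad y(10)=4,$$
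and $y(r)\ge2$ for $r\ge3$.

\begin{thm}\label{index}
Let $(R,\m)$ be an F-finite F-pure normal local ring of dimension $d\ge2$.
\begin{enumerate}
\item If $R$ is $\Q$-Gorenstein of index $r\ge2$, then
$$\fpt(\m)\le d-2+\frac{y(r)}r .$$
Equality occurs for all $d$, $r$ and $p$. For odd $r$ we have $y(r)=(r+1)/2$.
\item If $R$ is not $\Q$-Gorenstein, then $\fpt(\m)\le d-3/2$. Equality occurs
for all $d\ge3$ and $p$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $\tau:=\fpt(\m)-(d-2)>0$ and that $R=\overline R$.

(2) The inequality follows from Theorem \ref{main}. For equality, take $s=0$
and $g=t_1$ in the matrix of Lemma \ref{det}. This is the product of a smooth
germ and the cone over the cubic surface scroll, which is normal and not
$\Q$-Gorenstein. The description of the Cartier maps in the proof of that lemma
applies unchanged, and $z=w^2z_0$ vanishes to order two along $E$. So we may take
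$h=z^{\lceil(q-1)/2\rceil}$ and
$\xi=(t_1\cdots t_{d-2})^{q-1}z^{\lfloor(q-1)/2\rfloor}$. This gives
$\fpt(\m)\ge d-3/2$.

(1) The value $d-2+y(r)/r$ is attained by Example \ref{toric} (ii). For $r=2$
and for odd $r$, the remaining assertions follow from Theorem \ref{main} and
Example \ref{toric} (iii). Assume from now on that $r\ge4$ is even.

Let $S=\bigoplus_{i=0}^{r-1}\omega_R^{(i)}$ be the canonical cover, graded by
$\Z/r$ with $\omega_R$ in degree $-1$. It is a Gorenstein strongly F-regular
local ring, even when $p$ divides $r$ \cite{CR}. The socle of $H^d_\m(S)$ is
that of $H^d_\m(\omega_R)$. By Matlis duality, an element $\xi\in R$ is sent to
$1$ by a Cartier map on $R$, or on $S$, exactly when $\xi$ times the iterated
Frobenius does not kill this socle. So the two conditions are equivalent, and
the maximal ideal of $S$ has threshold greater than $d-2$. By Proposition
\ref{known} (3), $S$ is Gorenstein of minimal multiplicity, hence a hypersurface.

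Write $S$ as a power series ring in $d+1$ homogeneous variables, of degrees
$a_i$, modulo a homogeneous $f$ of degree $b$. Either $f$ has order two, or $S$
is regular and we take $f$ to be a variable of degree zero. We use three facts.
\begin{enumerate}
\item[(a)] $\sum a_i-b=1$ in $\Z/r$, because the socle has degree $-1$.
\item[(b)] For each prime $\ell\mid r$, the variables of degree prime to $\ell$
generate an ideal of height at least two in $S$. Indeed, this ideal contains
$\omega_RS$.
\item[(c)] Give the variables positive weights $w_i$, and suppose that every
nonconstant monomial of degree zero has weight at least $\theta$. Then
$\theta\,\fpt(\m)\le\sum w_i-w(f)$, where $w(f)$ is the least weight of a term
of $f$. Indeed, by Fedder's criterion, $\xi f^{q-1}$ has a term with all
exponents less than $q$ whenever $\xi$ is sent to $1$.
\end{enumerate}

Apply (c) with weight $1/2$ for the variables of nonzero degree and weight $1$
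for the others. Since $\tau>0$, at most three variables have nonzero degree.
Choose three variables $x_1,x_2,x_3$ which include these, and call the others
$t_1,\dots,t_{d-2}$. By (b), at least two of $a_1,a_2,a_3$ are odd. If $b$ is
even, then all three are odd by (a).

Let $\M$ be the set of monomials in $x_1,x_2,x_3$ obtained from the terms of
$f$ by replacing each factor $t_i$ with some nonconstant monomial of degree
zero in the $x_j$. For $w\in\R_{>0}^3$, let $\theta(w)$ be the least weight of
a nonconstant monomial of degree zero in the $x_j$, and let $w(\M)$ be the
least weight in $\M$. Giving every $t_i$ the weight $\theta(w)$ in (c), we get
\begin{equation}\label{wt}
0<\tau\,\theta(w)\le w_1+w_2+w_3-w(\M).
\end{equation}
Call $w$ \emph{admissible} if it is congruent modulo $\Z^3$ to an integer
multiple of $(a_1,a_2,a_3)/r$. Then $\theta(w)$ is a positive integer, so
$\tau$ is at most the right-hand side of \eqref{wt}.

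\emph{Case 1: $b\ne0$, and $f=x_1x_2-g(x_3,t)$ for some choice of coordinates.}
By (a), $a_3=1$. Represent $b$ by an integer with $0<b<r$. Then $x_3^b$ divides
$g$, so $(x_1,x_3)$ and $(x_2,x_3)$ have height one in $S$. By (b), $a_1$ and
$a_2$ are prime to $r$. Represent them by integers with $a_1+a_2=b$. By the
definition of $y(r)$, there are integers $x$ and $0<y\le y(r)$ with
$-a_2/r<x/y<a_1/r$. The weight
$$w=(ya_1/r-x,\ ya_2/r+x,\ y/r)$$
is admissible, and $w(\M)=yb/r$. Hence $\tau\le y/r$.

\emph{Case 2: $b=0$ and $x_1x_2\in\M$, up to renumbering.} Again $a_3=1$.
Represent $a_1$ by an integer with $0<a_1<r$. Then $w=(a_1,r-a_1,1)/r$ is
admissible and $w(\M)=1$. Hence $\tau\le1/r$.

\emph{Case 3: neither of the above.} We may assume that $\M$ contains no
$x_ix_j$ with $i\ne j$. This is clear if $b=0$, so let $b\ne0$. The quadratic
part of $f$ cannot restrict to $x_ix_j$ on a coordinate plane in any
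homogeneous coordinates, for the splitting lemma, which respects the grading,
would put us in Case 1. So there is no term $x_ix_j$ with $a_i\ne a_j$. There
is no term $x_it_l$ when some $x_j$ has degree zero, since we could exchange
$x_j$ and $t_l$. Finally, the quadratic terms in the variables of any one
degree add up to a square, which we make the square of a variable or zero.

By \eqref{wt} with $w=(1,1,1)$, $\M$ contains a monomial with at most two
factors. If $b$ were odd, $f$ would have order two and this monomial would be a
square, which is absurd. So $b$ is even, all $a_i$ are odd, and every monomial
in $\M$ has an even number of factors. Thus $x_1^2\in\M$, say. By \eqref{wt}
with $w=(2,1,1)$, we also have $x_2^2\in\M$, say. Then $b=2a_1=2a_2$, and
$2a_3=2$ by (a).

If $x_3^j\in\M$, then $j$ is even and $j\equiv b\bmod r$. If $x_ix_3^j\in\M$
with $i\le2$, then $a_i=ja_3$ and $2j\equiv b\bmod r$. Let $\beta$ be the least
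of all these numbers $j$ and $2j$; if there are none, let $\beta$ be any
positive integer congruent to $b$. Then $w=(\beta,\beta,2)/r$ is congruent to
$2(a_1,a_2,a_3)/r$, and $w(\M)=2\beta/r$. Hence $\tau\le2/r\le y(r)/r$.
\end{proof}

The gap between Gorenstein and non-Gorenstein rings persists for all values of
$\fpt(\m)$, once $d-1$ is replaced by the F-injective threshold. Let
$\mathrm{Tr}_q\colon\omega_R\to\omega_R$ be the trace of the $q$-th power map.
By \cite[Remark 2.7, Definition 3.1]{STV}, the \emph{F-injective threshold}
$\fit(\m)$ is the supremum of the $t\ge0$ such that
$$\sum_{q\ge q_0}\mathrm{Tr}_q(\m^{\lceil t(q-1)\rceil}\omega_R)=\omega_R
\quad\text{for all }q_0 .$$
The following is \cite[Conjecture 3.7]{STV}. As in \cite{TW}, \cite{STV} and
\cite{Pa}, the gap comes from the zeros of sections of $\omega_R$. Izumi's
theorem takes the place of finite generation and of intersection theory.

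\begin{thm}\label{stv}
An F-finite F-pure normal local ring $(R,\m)$ is quasi-Gorenstein if and only
if $\fpt(\m)=\fit(\m)$.
\end{thm}
\begin{proof}
The equality for quasi-Gorenstein rings is \cite[Lemma 3.3]{STV}. Suppose that
$R$ is not quasi-Gorenstein. We may complete $R$ and use the notation of Lemma
\ref{h}. Then $\mathrm{Tr}_q(w)$ is the functional $f\mapsto\Phi(w(f^q))$.

The extensions $\nu_j$ to $L$ of the order valuation of $A$ are divisorial
valuations centered at $\m$. Izumi's theorem \cite{Re} says that on a complete
local domain each such valuation is bounded by a constant times $\ord_\m$.
Since $\ord\Nm(h)=\sum f_j\nu_j(h)$, with $f_j$ the residue degrees, there is a
constant $C>0$ such that $\ord\Nm(h)\le C\ord_\m(h)$ for all nonzero $h\in R$.

Choose $\phi$ and $\xi\in\m^{n(q)}$ with $\phi(\xi)=1$. Let $0\ne w\in\omega_R$,
and let $h$ be as in Lemma \ref{h}. The divisor $\Div(w)$ is effective, and it
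is nonzero because $\omega_R$ is not free. By Lemma \ref{h} (1), $h\in R$ and
$\ord\Nm(h)\ge q-1$. So $\ord_\m(h)\ge(q-1)/C$. On the other hand,
$$\Phi(w(h\xi f^q))=w(\phi(\xi f^q))=w(f)\qquad(f\in R),$$
that is, $\mathrm{Tr}_q(h\xi w)=w$. Thus
$\mathrm{Tr}_q(\m^{n(q)+\lceil(q-1)/C\rceil}\omega_R)=\omega_R$ for all $q$,
and $\fit(\m)\ge\fpt(\m)+1/C$.
\end{proof}

\section{F-threshold vs.\ multiplicity}
Let $\a$ and $J$ be $\m$-primary ideals of a local ring $(R,\m)$, and let
$\nu(q)$ be the largest $n$ with $\a^n\not\subset J^{[q]}$. The
\emph{F-threshold} is $\fpt^J(\a)=\lim_q\nu(q)/q$; the limit exists by
\cite{DNP}. For a regular ring and $J=\m$ it is the F-pure threshold of $\a$.

The proof below follows the plan of de Fernex, Ein and Musta{\c{t}}{\u{a}}
\cite{DEM}: pass to initial terms and separate a convex set by a hyperplane.
Counting values of a valuation is the method of Newton-Okounkov bodies
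\cite{KK}. The additional point is to use all extensions of a monomial
valuation at once. The valuation basis which we construct is standard in
valuation theory (cf.\ \cite{TiW}).

\begin{thm}\label{hmtw}
Let $(R,\m)$ be a Noetherian local ring of characteristic $p>0$ and dimension
$d\ge1$. Let $J$ be generated by a system of parameters, and let $\a$ be
$\m$-primary. Then
$$\mult(\a)\ge\left(\frac d{\fpt^J(\a)}\right)^d\mult(J).$$
If $\widehat R$ is equidimensional, then equality holds if and only if some
positive powers of $\a$ and $J$ have the same integral closure.
\end{thm}
\begin{proof}
Put $c=\fpt^J(\a)$. Completion changes nothing, and $c$ does not increase
modulo a minimal prime. By the associativity formula, it suffices to prove the
inequality for a complete domain. Let $k$ be a coefficient field,
$J=(x_1,\dots,x_d)$ and $A=k[[x_1,\dots,x_d]]$. Let $K\subset L$ be the
fraction fields of $A\subset R$. Then $N=[L:K]=\mult(J)$.

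Order $\Q^d$ first by the coordinate sum $|\gamma|$ and then lexicographically.
Taking the least exponent of a power series defines a valuation $v$ on $K$ with
value group $\Z^d$ and residue field $k$. Let $v_1,\dots,v_s$ be its extensions
to $L$. Their value groups are lattices $\Gamma_j\subset\Q^d$; write
$e_j=[\Gamma_j:\Z^d]$, and let $f_j$ be the residue degrees. The valuation $v$
is the composite of the order valuation of $A$ and of divisorial valuations of
rational function fields over $k$. Each of these discrete valuation rings is
excellent, so it satisfies $\sum ef=\text{degree}$ in every finite extension.
Applying this at each stage gives $\sum e_jf_j=N$.

Put $\bar v=\min_jv_j$ and
$\gr L=\bigoplus_\gamma L_{\bar v\ge\gamma}/L_{\bar v>\gamma}$.

\begin{cl}
The natural injection $\gr L\to\prod_j\gr_{v_j}L$ is bijective.
\end{cl}
\begin{proof}[Proof of Claim]
The valuation rings of the $v_i$ are the localizations of one ring $O$, the
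integral closure in $L$ of the valuation ring of $v$, at its maximal ideals
$P_i$. Let $v_j(y)=\gamma$. Choose $m\ge1$ and $a\in K$ with $v(a)=m\gamma$.
There is $u\in O\setminus P_j$ with $uy^m/a\in O$. By the Chinese remainder
theorem we may assume that $u\equiv1\bmod P_j$ and $u\in P_i$ for $i\ne j$.
Then $u^2y$ has the same $v_j$-initial form as $y$, and $v_i(u^2y)>\gamma$ for
$i\ne j$.
\end{proof}
Thus $\gr L$ is free of rank $N$ over
$\gr K=k[x_1^{\pm1},\dots,x_d^{\pm1}]$. Lift a homogeneous basis to
$b_1,\dots,b_N\in L$. Then
\begin{equation}\label{basis}
\bar v\Bigl(\sum a_ib_i\Bigr)=\min_i\,(v(a_i)+\bar v(b_i))\qquad(a_i\in K),
\end{equation}
and the $b_i$ form a $K$-basis of $L$. After scaling, we may assume that
$a_0R\subset\bigoplus Ab_i\subset R$ for some nonzero $a_0\in A$. Let $C$ bound
the coordinates of all $\bar v(b_i)$. If all coordinates of $\gamma$ are at
least $C$, then the initial forms of elements of $R$ span $(\gr L)_\gamma$.

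For $n\ge1$ define
$$S_{j,n}=\{v_j(f)\mid0\ne f\in\a^n,\ v_j(f)=\bar v(f)\}.$$
Clearly $S_{j,n}+S_{j,n'}\subset S_{j,n+n'}$. If $\gamma\notin S_{j,n}$, then
every initial form of degree $\gamma$ of an element of $\a^n$ has zero $j$-th
component. Elements of $R$ whose initial forms are linearly independent modulo
those of $\a^n$ are linearly independent modulo $\a^n$. By the claim, therefore,
\begin{equation}\label{count}
\dim_kR/\a^n\ge\sum_jf_j\cdot
\#\{\gamma\in\Gamma_j\setminus S_{j,n}\mid\gamma_1,\dots,\gamma_d\ge C\}.
\end{equation}

Let $\gamma=\bar v(f)\in S_{j,n}$ with $f\in\a^n$, and put
$m=\lfloor\nu(q)/n\rfloor+1$. Then $f^m\in J^{[q]}$, so $a_0f^m=\sum a_ib_i$
with $a_i\in(x_1^q,\dots,x_d^q)A$. For each nonzero $a_i$, some coordinate of
$v(a_i)$ is at least $q$. By \eqref{basis}, some coordinate of $m\gamma$ is at
least $q-O(1)$. Letting $q\to\infty$, we find that $c>0$ and
$\max_i\gamma_i\ge n/c$.

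The set $\bigcup_nS_{j,n}/n$ is closed under rational convex combinations. So
its closure is convex, and we have just seen that it misses the open convex set
where all coordinates are less than $1/c$. Separating the two sets, we obtain
$\lambda_{j1},\dots,\lambda_{jd}\ge0$ with sum $1$ such that
\begin{equation}\label{sep}
\textstyle\sum_i\lambda_{ji}\gamma_i\ge n/c\qquad
\text{for all $n$ and all }\gamma\in S_{j,n}.
\end{equation}
No $\lambda_{ji}$ is zero, since \eqref{count} is finite. The lattice
$\Gamma_j$ has covolume $1/e_j$. Counting its points in the simplex below the
hyperplane \eqref{sep} and letting $n\to\infty$ in \eqref{count}, we get
$$\mult(\a)\ge\sum_j\frac{e_jf_j}{c^d\,\lambda_{j1}\cdots\lambda_{jd}}
\ge\Bigl(\frac dc\Bigr)^dN$$
by the inequality of arithmetic and geometric means.

Suppose that equality holds for the domain $R$. Then all $\lambda_{ji}$ equal
$1/d$. For $0\ne f\in\a$, the value $\bar v(f)$ lies in some $S_{j,1}$, so
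$|\bar v(f)|\ge d/c$ by \eqref{sep}. The valuations $|v_j|$ are the Rees
valuations of $J$, normalized to take the value $1$ on $J$. Hence the rational
number $\theta=\min_j|v_j|(\a)$ is at least $d/c$, and
$\a^m\subset\overline{J^{m\theta}}$ when $m\theta\in\Z$. This gives
$\mult(\a)\ge\theta^d\mult(J)$, so $\theta=d/c$ and the two ideals have the same
multiplicity. By Rees's theorem \cite[Theorem 11.3.1]{SH},
$\overline{\a^m}=\overline{J^{m\theta}}$. If $\widehat R$ is only
equidimensional, equality for $R$ forces equality, with the same $c$, modulo
every minimal prime of $\widehat R$. Integral dependence can be checked modulo
these primes, so the same conclusion holds.

Conversely, let $\overline{\a^m}=\overline{J^n}$. Then
$\mult(\a)=(n/m)^d\mult(J)$. For some fixed $i_0$ and all $i$ we have
$\a^{m(i+i_0)}\subset J^{ni}$, and $J^{dq}\subset J^{[q]}$. So $c\le dm/n$,
and the inequality is an equality.
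\end{proof}

\end{document}
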